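\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Bounded filtered symplectic homology and\\ degenerate closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat\mu}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}
\maketitle

\begin{abstract}
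We consider star-shaped hypersurfaces in $\R^{2n}$ whose closed characteristics are isolated, but possibly degenerate. If filtered symplectic homology has dimension at most $D$ over $\F_p$ for one prime $p>nD+1$, we show that the actions of the homologically visible closed characteristics lie in at most $24n^2D^2$ commensurability classes. If no multiplier is a root of unity other than $1$, a bound $D$ over $\F_2$ allows at most $24n^2D^3$ simple closed characteristics with a visible iterate. These are effective converses to a theorem of \c{C}ineli, Ginzburg and G\"urel. They contain the conjectured homological characterization of nondegenerate pseudo-rotations.
\end{abstract}

\tableofcontents

\section{Introduction}

Morse theory gives lower bounds for the number of closed orbits of a Reeb flow. This paper is about upper bounds. We show that the dimension of filtered symplectic homology limits the number of closed orbits which contribute to it. Our estimates are explicit, and they require neither nondegeneracy nor any condition on the indices.

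\medskip

\noindent{\sc Dynamical background.} Let $W\subset\R^{2n}$, $n\ge2$, be a compact star-shaped domain whose boundary is smooth and transverse to the radial vector field. A {\bf closed characteristic} $x$ is a periodic Reeb orbit on $\p W$, considered up to time shift. Its {\bf action} $\cA(x)$ is its period, and $\Spec$ is the set of all actions. We write $x^k$ for the $k$-th iterate, and call $x$ {\bf simple} if it is not a proper iterate. The {\bf multipliers} of $x$ are the eigenvalues of its linearized return map. We assume throughout that the closed characteristics are {\bf isolated}, meaning that only finitely many have action below any given bound. The flow is a {\bf pseudo-rotation} if it has finitely many simple closed characteristics.

Let $SH^t_*(W;\F)$ be the symplectic homology of $W$ below the action level $t$, with coefficients in a field $\F$, and set
$$
D(W;\F):=\sup_{0<t\notin\Spec}\dim SH^t_*(W;\F).
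$$
\c{C}ineli, Ginzburg and G\"urel proved that $D(W;\F)=1$ for dynamically convex pseudo-rotations \cite[Theorem~C]{CGG1}. This is the main step in their proof of the multiplicity conjecture for dynamically convex flows. They then showed that $D(W;\F)<\infty$ for every pseudo-rotation, and raised the question of the converse \cite[\S1.2.3]{CGG2}. They point out that it is open even for nondegenerate flows with $D=1$. In that case they prove that there are at most $n$ simple orbits whose iterates have indices of constant parity, but they obtain no bound on the other simple orbits. The upper bounds in \cite{CGG3} assume that the flow is a pseudo-rotation.

For degenerate flows the question needs some care. Each closed characteristic has a local homology group $SH_*(x;\F)$, whose definition we recall in \S\ref{sec:local}. We say that $x$ is {\bf visible} over $\F$ if this group is nonzero. A simple closed characteristic is {\bf essential} over $\F$ if one of its iterates is visible. As noted in \cite{CGG2}, the other ones leave no trace in filtered symplectic homology.

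\medskip

\noindent{\sc Main results.} Two positive numbers are {\bf commensurable} if their ratio is rational. Our first theorem allows arbitrary multipliers.

\begin{theorem}\label{thm:classes}
Let $p$ be a prime such that $D:=D(W;\F_p)$ satisfies $p>nD+1$. The actions of the closed characteristics which are visible over $\F_p$ lie in at most $24n^2D^2$ commensurability classes.
\end{theorem}

The second theorem counts the orbits themselves. It allows the multiplier $1$ with any multiplicity, and makes no assumption on the nonlinear part of the return maps.

\begin{theorem}\label{thm:count}
Assume that no simple closed characteristic has a multiplier which is a root of unity different from $1$. If $D:=D(W;\F_2)$ is finite, then at most $24n^2D^3$ simple closed characteristics are essential over $\F_2$.
\end{theorem}

Irrational ellipsoids have $D=1$ and $n$ pairwise incommensurable actions, so both bounds have to grow with $n$.

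We call a simple closed characteristic {\bf dyadic} if each root of unity among its multipliers has order $2^a$ for some $a\ge0$. The next statement makes no assumption on the other orbits.

\begin{corollary}\label{cor:dyadic}
If $D(W;\F_p)\le D$ for all primes $p$, then at most $24n^2D^3$ dyadic simple closed characteristics are essential over $\Q$.
\end{corollary}

\begin{proof}
An orbit which is visible over $\Q$ is visible over every field. By Theorem~\ref{thm:classes} for a large prime, the orbits in question lie in at most $24n^2D^2$ commensurability classes. By Lemma~\ref{lem:simult} below, each class contains at most $D(W;\F_2)$ of them.
\end{proof}

\noindent{\sc Nondegenerate flows.} Here every orbit is visible over $\F_2$, and we obtain a complete answer to the question above. Assertion (ii) was conjectured in \cite[\S1.2.3]{CGG2}.

\begin{corollary}\label{cor:nondeg}
Assume that all closed characteristics are nondegenerate.

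{\rm(i)} The flow is a pseudo-rotation if and only if $D(W;\F_2)<\infty$.

{\rm(ii)} The flow is a dynamically convex pseudo-rotation if and only if $\dim SH^t_*(W;\F)=1$ for all $t>0$ and all fields $\F$.
\end{corollary}

\begin{proof}
In (i), one implication is Theorem~\ref{thm:count} and the other is the boundedness theorem of \cite{CGG2}. In (ii), the direct implication is \cite[Theorem~C]{CGG1}. Conversely, the flow is a pseudo-rotation by (i). It is proved in \cite[\S1.2.3]{CGG2} that a nondegenerate flow is dynamically convex if $SH^t_*$ is one-dimensional over $\Q$ and over $\F_2$ for all $t>0$.
\end{proof}

\begin{remark}
We do not prove that a single commensurability class contains only finitely many essential orbits which are not dyadic. Such an orbit can be visible while an odd iterate is not, and a longer simple orbit can then take the place of that iterate. Our argument does not exclude an infinite cascade of this kind.
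\end{remark}

\noindent{\sc Method and earlier work.} We start from an argument of \cite{CGG1}, which builds on work of Seidel \cite{Se}, Shelukhin and Zhao \cite{SZ}, and Shelukhin \cite{Sh}. By the Smith inequality, the dimension of $SH^t_*(W;\F_p)$ is equal to its maximum on arbitrarily long intervals. We study the sum $\sigma(t)$ of the degrees of a homogeneous basis on these intervals. We prove that the jumps of $\sigma$ are sums of local invariants of the closed characteristics, and that these invariants repeat along periodic sets of iterates. Each commensurability class then contributes a definite amount to the variance of the increments of $\sigma$, whereas index estimates bound this variance from above. The idea of counting sawtooth functions through the mean square of their sum is familiar from the theory of integral factorial ratios, see \cite{So}.

\medskip

\noindent{\sc Structure of the paper.} Section~\ref{sec:model} describes a finite dimensional model for filtered symplectic homology and collects the classical facts that we use. In \S\ref{sec:drift} we define the drift of a closed characteristic, and we use the Gysin sequence to show that it governs the jumps of $\sigma$. Theorems~\ref{thm:classes} and~\ref{thm:count} are proved in \S\ref{sec:count}.

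\section{Filtered symplectic homology}\label{sec:model}

\subsection{The finite dimensional model}

We identify $\R^{2n}$ with $\C^n$, write $S^1=\R/\Z$, and denote by $C_k\subset S^1$ the subgroup of order $k$. Let $H$ be the positively $2$-homogeneous function with $H^{-1}(1)=\p W$, and let $c_H$ be a Lipschitz constant for $\nabla H$. Up to scaling and time shift, the nonzero critical points of
$$
\Phi_t(\gamma):=\int_{S^1}\Big(\frac12\langle-i\dot\gamma,\gamma\rangle-tH(\gamma)\Big)\,d\theta,\qquad\gamma:S^1\to\C^n,
$$
are the closed characteristics of action $t$.

We use the saddle point reduction of Amann and Zehnder \cite{AZ,CZ}. Let $E_N$ be the space of loops with Fourier modes in $[-N,N]$. Its real dimension is $2s_N$, where $s_N:=n(2N+1)$. For $0\le t<T_N:=2\pi(N+1)/c_H$ and $v\in E_N$, the function $\Phi_t(v+\cdot)$ has a unique critical point $\psi_t(v)\in E_N^\perp$, given by the contraction principle. The function
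$$
f_t^N(v):=\Phi_t(v+\psi_t(v))
$$
is $S^1$-invariant and $2$-homogeneous. It is of class $C^1$ in $(t,v)$ with locally Lipschitz derivative, and $\p_tf_t^N(v)=-\int H(v+\psi_t(v))<0$ for $v\ne0$. Its critical points correspond to those of $\Phi_t$. By the implicit function theorem in $H^1$, it is smooth near the nonzero critical points, since the corresponding loops avoid the origin.

Let $B_N\subset E_N$ be the unit ball and $Y_t^N:=\{v\in\p B_N: f_t^N(v)\le0\}$. For $t\in(0,T_N)\setminus\Spec$ one has
\begin{equation}\label{eq:model}
SH_j^t(W;\F)\simeq H_{j+s_N}(B_N,Y_t^N;\F).
\end{equation}
This is the comparison between Floer homology and generating function homology \cite{V2}, see also \cite{GR}. We use no other property of Floer homology, so that \eqref{eq:model} can also be read as a definition. For small $t$ the group is $\F$, in degree $n$.

The map $\gamma\mapsto\gamma(q\,\cdot)$ identifies $E_{\lfloor N/q\rfloor}$ with the fixed space of $C_q$ in $E_N$, and $\Phi_t(\gamma(q\,\cdot))=q\Phi_{t/q}(\gamma)$. By uniqueness of $\psi_t$ we obtain
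\begin{equation}\label{eq:fixed}
(B_N,Y_t^N)^{C_q}=(B_{\lfloor N/q\rfloor},Y_{t/q}^{\lfloor N/q\rfloor}).
\end{equation}

\subsection{Local homology}\label{sec:local}

The equation $f^N_{\tau(v)}(v)=0$ defines an invariant function $\tau$ with values in $(0,T_N)$ on an open subset of $\p B_N$, and $Y_t^N\setminus Y_s^N=\{s<\tau\le t\}$. Each closed characteristic $x$ with $t=\cA(x)<T_N$ gives an isolated critical circle $S_x$ of $\tau$ at level $t$, and there are no other critical points. If $x$ is the $k$-th iterate of a simple orbit, then $S_x$ has isotropy group $C_k$. For a small invariant tubular neighbourhood $U$ of $S_x$, the {\bf local pair} and the {\bf local homology} of $x$ are
$$
Z_x^N:=\big((U\cap\{\tau<t\})\cup S_x,\ U\cap\{\tau<t\}\big),\qquad SH_j(x;\F):=H_{j+s_N-1}(Z_x^N;\F).
$$
The pair $Z_x^N$ fibers over the circle $S_x$. Hence its Euler characteristic vanishes, and $SH_*(x;\F)$ has even dimension.

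On a slice to $S_x$, the nullity of $\tau$ is the geometric multiplicity $\nu(x)$ of the multiplier $1$. Its Morse index is $s_N-1+\mu_-(x)$, where $\mu_-$ is the lower Conley--Zehnder index. The mean index $\hmu(x)$ is homogeneous under iteration and satisfies
$\hmu-(n-1)\le\mu_-\le\mu_-+\nu\le\hmu+(n-1)$. We refer to \cite{CZ,Lo} for these facts. Therefore
\begin{equation}\label{eq:support}
SH_j(x;\F)=0\quad\mbox{unless}\quad\hmu(x)-n+1\le j\le\hmu(x)+n.
\end{equation}
Since the Hessian of $H$ is bounded, we also have $|\hmu(x)|\le\rho_0\cA(x)$ for a constant $\rho_0$.

Let $V\to S_x$ be an $S^1$-equivariant vector bundle. The {\bf suspension} of $Z_x^N$ by $V$ is the Thom pair of the pull-back of $V$ to $Z_x^N$. We regard two $S^1$-pairs as equivalent if they are related by equivariant homotopy equivalences and excisions. The next lemma is a form of the shifting theorem of Gromoll and Meyer \cite{GM1,GM2}. For star-shaped hypersurfaces, see also \cite{V1}.

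\begin{lemma}\label{lem:susp}
{\rm(i)} $Z_x^{N+1}$ is equivalent to the suspension of $Z_x^N$ by a complex vector bundle.

{\rm(ii)} If $\nu(x^q)=\nu(x)$, then $Z_{x^q}^N$ is equivalent to a suspension of $Z_x^{\lfloor N/q\rfloor}$, on which $S^1$ acts through its $q$-th power. If $q$ is odd, the vector bundle is complex.
\end{lemma}

\begin{proof}
In both cases we exhibit an invariant submanifold through the critical circle, which consists of nondegenerate fiberwise critical points of $\tau$ for a tubular projection. The equivariant Morse lemma with parameters then writes $\tau$ as the sum of its restriction and of a nondegenerate quadratic form on the fibers. By the shifting theorem, the local pair is the suspension by the negative bundle.

(i) Extend $\tau$ to a $0$-homogeneous function and project along the modes $\pm(N+1)$. The fiberwise critical points are given by the corresponding components of $\psi_t$, and the restriction of $\tau$ to them is the function $\tau$ for $E_N$. The fiberwise Hessian is positive definite on the mode $N+1$ and negative definite on the mode $-(N+1)$. The negative bundle is therefore isomorphic to the product bundle whose fiber is the latter mode.

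(ii) Take the fixed set of $C_q$, described by \eqref{eq:fixed}. It is fiberwise critical by symmetry, and the normal Hessian is nondegenerate because the nullities agree. The fiber of the negative bundle is a real representation of the cyclic isotropy group, without nonzero $C_q$-invariant vectors. If $q$ is odd, it has no one-dimensional summand, and hence admits an invariant complex structure.
\end{proof}

In particular $SH_*(x;\F)$ does not depend on $N$, which we drop from the notation.

\section{The drift of a closed characteristic}\label{sec:drift}

\subsection{Smith theory and the Gysin sequence}

From now on we fix a prime $p$. Cohomology has coefficients in $\F_p$, and visible means visible over $\F_p$. We set $G:=C_p$ and $d(x):=\dim SH_*(x;\F_p)$. For $\Gamma\in\{1,G,S^1\}$ we denote Borel cohomology by
$$
h^j_\Gamma(t):=H_\Gamma^{j+s_N}(B_N,Y_t),\qquad H^j_\Gamma(x):=H_\Gamma^{j+s_N-1}(Z_x),
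$$
and we omit $\Gamma$ when it is trivial. We write $t\pm$ for $t\pm\eps$ with $\eps>0$ small. Equivariant Morse theory \cite[Chapter~I]{Ch} for the triple $(B_N,Y_{t+},Y_{t-})$ gives exact sequences
\begin{equation}\label{eq:les}
\ldots\to h^j_\Gamma(t+)\to h^j_\Gamma(t-)\to\bigoplus_{\cA(x)=t}H^{j+1}_\Gamma(x)\stackrel{\delta_\Gamma}{\longrightarrow}h^{j+1}_\Gamma(t+)\to\ldots
\end{equation}
They are compatible with change of group and with restriction to fixed sets.

The ring $R:=H^*(BG)$ is free over $H^*(BS^1)=\F_p[u]$, with basis $1,\eta$ and $\deg\eta=1$. We use the following facts about a pair $X$ of compact Euclidean neighbourhood retracts with an $S^1$-action, see \cite[Chapter~VII]{Br}.
\begin{itemize}
\item[(a)] The restriction $r:H^*_G(X)\to R\otimes H^*(X^G)$ becomes an isomorphism after inverting $u$.
\item[(b)] We have $\dim H^*(X^G)\le\dim H^*(X)$. If equality holds, then $H^*_G(X)\to H^*(X)$ is surjective, $H^*_G(X)$ is free over $R$, and $r$ is injective.
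\item[(c)] The natural map $R\otimes_{\F_p[u]}H^*_{S^1}(X)\to H^*_G(X)$ is an isomorphism. This is the Leray--Hirsch theorem for the bundle of Borel constructions with fiber $S^1/G$, on which $\eta$ restricts to a generator.
\end{itemize}
Facts (a) and (c) hold for each $Z_x$, as a direct summand of the corresponding statements for $(Y_{t+},Y_{t-})$.

If $x$ is the $p$-th iterate of a closed characteristic, we denote the latter by $x'$, so that $Z_x^G=Z_{x'}$. Otherwise $Z_x^G$ is empty, and all groups attached to $x'$ are understood to be zero.

The graded $\F_p[u]$-module $M_x:=H^*_{S^1}(x)$ is finitely generated. By (a) and (c), its rank is $d(x')$. We write its torsion submodule as
\begin{equation}\label{eq:torsion}
\bigoplus_{i=1}^{b(x)}\F_p[u]/(u^{\ell_i}),\qquad\ell_i\ge1,
\end{equation}
with generators of degrees $g_i$. The Gysin sequence yields the short exact sequence
\begin{equation}\label{eq:Gysin}
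0\to M_x/uM_x\to H^*(x)\to\ker(u|_{M_x})\to0,
\end{equation}
in which the surjection has degree $-1$. Consequently
\begin{equation}\label{eq:localSmith}
d(x)=d(x')+2b(x).
\end{equation}

\begin{lemma}\label{lem:simult}
Let $x_1,\dots,x_l$ be distinct dyadic simple closed characteristics which are essential over $\F_2$ and have commensurable actions. Then $l\le D(W;\F_2)$.
\end{lemma}

\begin{proof}
Take $p=2$ and let $y_i$ be a visible iterate of $x_i$. Since $x_i$ is dyadic, the odd iterates of $y_i$ have the same nullity as $y_i$. They are visible by Lemma~\ref{lem:susp}. By \eqref{eq:localSmith}, all iterates of $y_i$ are then visible. At a common multiple $t$ of the $\cA(y_i)$, the sequence \eqref{eq:les} gives $2l\le\dim h^*(t-)+\dim h^*(t+)$.
\end{proof}

\subsection{Definition of the drift}

Let $Z$ be an $S^1$-pair with an equivariant map to a circle $S^1/C_k$. Its fixed pair $Z^G$ is empty if $p\nmid k$. Otherwise it is a pair of the same kind for $S^1/G\simeq S^1$, with $k$ replaced by $k/p$. We can thus define a graded subspace $K(Z)\subset H^*(Z)$ recursively, by setting $K(\emptyset):=0$ and
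\begin{equation}\label{eq:K}
K_G(Z):=r^{-1}\big(R\otimes K(Z^G)\big),\qquad K(Z):=\mathrm{im}\big(K_G(Z)\to H^*(Z)\big).
\end{equation}
We write $K_G(x)$ and $K(x)$ for $Z=Z_x$. The {\bf jump polynomial} and the {\bf drift} of $x$ are
$$
c_x(z):=\sum_j\dim\big(H^j(x)/K^j(x)\big)z^j-\sum_j\dim K^j(x)\,z^{j-1},\qquad m(x):=\frac{dc_x}{dz}(1).
$$

\begin{lemma}\label{lem:invariance}
The polynomial $c_x$ does not depend on $N$. If $q$ is prime to $2p$ and $\nu(x^q)=\nu(x)$, then $c_{x^q}$ is the product of $c_x$ and a power of $z$.
\end{lemma}

\begin{proof}
Letting $S^1$ act through its $q$-th power changes the action of $G$ by an automorphism, which does not affect $K$. By Lemma~\ref{lem:susp}, it remains to show that the Thom isomorphism of a complex bundle $V\to S^1/C_k$ preserves $K$. This is clear if $p\nmid k$, since then $K_G=H^*_G$.

If $p\mid k$, the equivariant Thom isomorphism of $V$ restricts on the fixed pair to the Thom isomorphism of $V^G$, multiplied by the equivariant Euler class of $V/V^G$. Over a circle, $V/V^G$ is a sum of trivial complex line bundles on which $G$ acts by nontrivial characters. Its Euler class is therefore a nonzero multiple of a power of $u$. Multiplication by $u$ is injective on $R\otimes(H^*(Z^G)/K(Z^G))$, so this factor does not change the preimage in \eqref{eq:K}. We conclude by induction on $k$.
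\end{proof}

\begin{lemma}\label{lem:positive}
Let $p=2$ and let $x$ be a simple closed characteristic, none of whose multipliers is a root of unity different from $1$. Then $m(x^k)\ge0$ for all $k\ge1$.
\end{lemma}

\begin{proof}
We have $Z_x=S^1\times L$, where $L$ is the local pair in a slice. Thus $H^*(Z_x)=A\oplus eA$, with $A=H^*(L)$ and $e$ the generator of $H^1(S^1)$. By Lemma~\ref{lem:susp}, $Z_{x^k}$ is a suspension of $Z_x$, with $S^1$ acting through its $k$-th power. We claim that, for any suspension of this form by a bundle $V$, the Thom isomorphism identifies $K$ with $A$ or with $eA$.

If $k$ is odd, then $G$ acts by a half turn on the first factor and $K=A$. If $k$ is even, then $G$ acts trivially on $Z_x$. We have $R=\F_2[\eta]$, and $r$ is multiplication by the Euler class of $V/V^G$. This class is $\eta^l$ or $\eta^{l-1}(\eta+e)$, where $l$ is the rank of $V/V^G$. In the first case $K$ is the same as for the fixed pair. In the second case we use
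$$
(\eta+e)(a+eb)=\eta a+e(a+\eta b),\qquad a,b\in R\otimes A.
$$
This element lies in $R\otimes A$ if and only if $a=\eta b$, and it lies in $R\otimes eA$ if and only if $a=0$. Setting $\eta=0$ gives $K=eA$ in both cases. The claim follows by induction.

Up to a power of $z$, the polynomial $c_{x^k}$ is therefore either zero, or the product of $z-z^{-1}$ and the Poincar\'e polynomial of $A$.
\end{proof}

\subsection{Intervals of maximal dimension}\label{sec:max}

For the rest of the paper we assume that $D:=D(W;\F_p)$ is finite. Following \cite{CGG1}, we choose an interval $J_0=[\alpha,\beta]$, $0<\alpha<\beta$, which is disjoint from $\Spec$ and on which $\dim h^*(t)=D$, and we set $J_j:=p^jJ_0$. We choose $\alpha$ and $\beta$ so that no endpoint of any $J_j$ lies in $\Spec$. By \eqref{eq:fixed} and (b),
$$
\dim h^*(t)=D\qquad\mbox{for all }t\in J_j\setminus\Spec,\ j\ge0.
$$
For $j\ge1$ we are thus in the equality case of (b). Let $P_t(z)$ be the Poincar\'e polynomial of $h^*(t)$.

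\begin{proposition}\label{prop:jump}
Let $t\in J_j\cap\Spec$, and let $x$ range over the closed characteristics of action $t$.

{\rm(i)} In \eqref{eq:les} we have $\ker\delta=\bigoplus_xK(x)$, and therefore $P_{t+}-P_{t-}=\sum_xc_x$.

{\rm(ii)} For each $x$ we have $\dim K(x)=d(x)/2$, so that $c_x(1)=0$.

{\rm(iii)} If $d(x)>0$ and $d(x')=0$, then $m(x)\ge2$.
\end{proposition}

\begin{proof}
We argue by induction on $j$, for all $N$ with $T_N>p^j\beta$ at once. There is nothing to prove for $j=0$.

(i) The restriction $h^*_G(t+)\to R\otimes h^*((t/p)+)$ is injective by (b). Hence a class lies in $\ker\delta_G$ if and only if its restriction to the fixed set lies in the kernel of the map $\delta$ at level $t/p$, tensored with $R$. By the induction hypothesis,
\begin{equation}\label{eq:kerG}
\ker\delta_G=\bigoplus_xK_G(x).
\end{equation}
By exactness, $\ker\delta_G$ and $\ker\delta$ are the images of $h^*_G(t-)$ and $h^*(t-)$. Since $h^*_G(t-)\to h^*(t-)$ is surjective by (b), so is $\ker\delta_G\to\ker\delta$. This proves the first assertion. The second follows by counting dimensions in \eqref{eq:les}.

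(ii) By (c), we can view $M_x$ as a submodule of $H^*_G(x)=M_x\oplus\eta M_x$, and we have $\ker\delta_G=R\otimes_{\F_p[u]}\ker\delta_{S^1}$. Set $K_x:=K_G(x)\cap M_x$. It follows from \eqref{eq:kerG} that
$$
\ker\delta_{S^1}=\bigoplus_xK_x,\qquad K_G(x)=R\otimes_{\F_p[u]}K_x.
$$
The quotient $M_x/K_x$ embeds in $h^*_G(t+)$, which has no $u$-torsion. It is therefore free, so $K_x$ is a direct summand of $M_x$ which contains \eqref{eq:torsion}. By (a) and \eqref{eq:K}, the rank of $K_x$ is $\dim K(x')$, which equals $d(x')/2$ by induction. Now \eqref{eq:Gysin} identifies $K(x)$ with $K_x/uK_x$. Its dimension is $d(x')/2+b(x)$, and this is $d(x)/2$ by \eqref{eq:localSmith}.

(iii) In this case $M_x=K_x$ is the module \eqref{eq:torsion}, with $b(x)\ge1$. By \eqref{eq:Gysin}, the space $K(x)$ has a basis in degrees $g_i$, and $H^*(x)/K(x)$ has a basis in degrees $g_i+2\ell_i-1$. Hence $c_x=\sum_iz^{g_i-1}(z^{2\ell_i}-1)$ and $m(x)=2\sum_i\ell_i$.
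\end{proof}

We set $\sigma(t):=\frac{dP_t}{dz}(1)$. By (i), the jump of $\sigma$ at $t\in J_j\cap\Spec$ is $\sum_{\cA(x)=t}m(x)$. By \eqref{eq:support}, all the exponents in the definition of $c_x$ lie in $[\hmu(x)-n,\hmu(x)+n]$. Together with (ii) and \eqref{eq:les}, this gives
\begin{equation}\label{eq:bounds}
|m(x)|\le n\,d(x),\qquad\sum_{\cA(x)=t}d(x)\le2D.
\end{equation}
In particular, at most $D$ visible orbits have action $t$.

\section{Counting commensurability classes}\label{sec:count}

We keep the notation of \S\ref{sec:max}. Both theorems follow from the next statement.

\begin{proposition}\label{prop:main}
Assume that $p>nD+1$, or that $m(x)\ge0$ for all closed characteristics $x$. Then the actions of the visible closed characteristics lie in at most $24n^2D^2$ commensurability classes.
\end{proposition}

The proof is given in \S\ref{sec:variance}. We set $\gamma:=nD+1$ under the first assumption and $\gamma:=1$ under the second, so that $\gamma<p$.

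\subsection{Density of the visible orbits}

For a closed characteristic $y$, let $\cQ_y\subset\Z$ consist of the integers $q$ prime to $2p$ such that $\lambda^q\ne1$ for all multipliers $\lambda\ne1$ of $y$. For $q>0$ the last condition means that $\nu(y^q)=\nu(y)$. The roots of unity among the multipliers have at most $n-1$ distinct orders. Hence $\cQ_y$ is periodic, and it contains all integers prime to some set of at most $n+1$ primes. Its density $\omega_y$ thus satisfies $\omega_y\ge2^{-n-1}$.

We call $y$ a {\bf root} if it is not of the form $x^q$ with $1<q\in\cQ_x$. Every closed characteristic can be written uniquely as $y^q$, with $y$ a root and $q\in\cQ_y$. Indeed, for $x$ simple, the root of $x^k$ is $x^l$, where $l$ is the least common multiple of the following divisors of $k$: those which are powers of $2$ or of $p$, and those which are orders of multipliers of $x$.

By Lemma~\ref{lem:susp} we have $d(y^q)=d(y)$ for $0<q\in\cQ_y$. One of these orbits has its action in some $J_j$. Proposition~\ref{prop:jump}(ii), Lemma~\ref{lem:invariance} and \eqref{eq:bounds} therefore give
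\begin{equation}\label{eq:mroot}
m(y^q)=m(y),\qquad|m(y)|\le2nD.
\end{equation}
Below, $y$ always ranges over the visible roots. For a finite set $\cF$ of visible roots we write $\eps(\cF):=\sum_{y\notin\cF}1/\cA(y)$. Then
\begin{equation}\label{eq:tail}
\#\{x\mbox{ visible}:\cA(x)\in J_j,\ \mbox{the root of $x$ is not in }\cF\}\le\eps(\cF)\frac{\beta}{\beta-\alpha}|J_j|.
\end{equation}

\begin{lemma}\label{lem:density}
The series $\sum_y1/\cA(y)$ converges. If a commensurability class $\kappa$ contains the action of a visible orbit, then
$$
a_\kappa:=\sum_{\cA(y)\in\kappa}\frac{m(y)\,\omega_y}{\cA(y)}>0.
$$
\end{lemma}

\begin{proof}
Let $\Theta$ be a union of commensurability classes. Let $e_j$ be the number of $t\in J_j\cap\Theta$ which are actions of visible orbits, and let $S_j$ be the sum of the drifts of these orbits. For at most $e_{j-1}$ of these values, $t/p$ is also the action of a visible orbit. Each of those contributes at least $-2(\gamma-1)$ to $S_j$, by \eqref{eq:bounds} or by the assumption $m\ge0$. Each of the others contributes at least $2$, by Proposition~\ref{prop:jump}(iii). Hence
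\begin{equation}\label{eq:rec}
S_j\ge2(e_j-\gamma e_{j-1}).
\end{equation}

First take $\Theta=(0,\infty)$, so that $S_j=\sigma(p^j\beta)-\sigma(p^j\alpha)$. By \eqref{eq:support} and \eqref{eq:les}, the degrees of $h^*(t)$ have absolute value at most $\rho_0t+n$. Thus $S_j=O(p^j)$, and since $\gamma<p$ we deduce from \eqref{eq:rec} that $e_j=O(p^j)$. At most $De_j$ visible orbits have their action in $J_j$. Each root $y$ accounts for $\omega_y|J_j|/\cA(y)+O(1)$ of them as $j\to\infty$. The finite partial sums of $\sum_y\omega_y/\cA(y)$ are therefore uniformly bounded. Since $\omega_y\ge2^{-n-1}$, the first assertion follows.

Now take $\Theta=\kappa$. By \eqref{eq:mroot} and \eqref{eq:tail} we have $S_j/|J_j|\to a_\kappa$. The number $e:=\limsup e_j/|J_j|$ is finite by the above, and positive because one visible root already gives a set of actions of positive density. As $|J_j|=p|J_{j-1}|$, inequality \eqref{eq:rec} yields $a_\kappa\ge2e(1-\gamma/p)>0$.
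\end{proof}

\subsection{The increments of the total degree}

For $w>0$ and a visible root $y$, define
$$
F^y_w(t):=m(y)\cdot\#\{q\in\cQ_y:t<q\cA(y)\le t+w\},\qquad t\in\R.
$$
This is a step function with a period $L_y$ which is an integer multiple of $\cA(y)$ and does not depend on $w$. If $t$ and $t+w$ lie in $J_j\setminus\Spec$, then
\begin{equation}\label{eq:increment}
\sigma(t+w)-\sigma(t)=\sum_yF^y_w(t).
\end{equation}
Let $\Omega$ be the closure of the image of $\R$ in the compact group $\prod_y\R/L_y\Z$, with its Haar probability measure. We view $F^y_w$ as a function on $\Omega$. Its $L^1$-norm is at most $2nDw/\cA(y)$, so that by Lemma~\ref{lem:density} the series
$$
F^\kappa_w:=\sum_{\cA(y)\in\kappa}F^y_w,\qquad F_w:=\sum_\kappa F^\kappa_w
$$
converge absolutely in $L^1(\Omega)$. Their sums are integer-valued almost everywhere. Their means are $a_\kappa w$ and $aw$, where $a:=\sum_\kappa a_\kappa$.

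Let $t$ be uniformly distributed in $J_j$, and let $w,w'>0$. As $j\to\infty$, we have
\begin{equation}\label{eq:law}
\big(\sigma(t+w)-\sigma(t),\ \sigma(t+w')-\sigma(t)\big)\longrightarrow(F_w,F_{w'})\quad\mbox{in distribution.}
\end{equation}
Indeed, for the sum over a finite set $\cF$ in \eqref{eq:increment}, this is Weyl's equidistribution theorem, since the discontinuities form a null set. By \eqref{eq:mroot} and \eqref{eq:tail}, the remaining terms have $L^1$-norm $O(\eps(\cF))$, uniformly in $j$.

\begin{lemma}\label{lem:bounded}
For every $w>0$ we have $|F_w-aw|\le2nD$ almost everywhere on $\Omega$.
\end{lemma}

\begin{proof}
Fix an integer $M\ge1$, a length $\ell>Mw$ and a finite set $\cF$ of visible roots. Cut $J_j$ into intervals of length $\ell$ and one shorter interval. Call an interval of length $\ell$ \emph{clean} if every visible orbit with action in it has its root in $\cF$. By \eqref{eq:tail}, the clean intervals fill a proportion $1-O(\ell\eps(\cF))-o(1)$ of $J_j$ as $j\to\infty$.

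\smallskip\noindent{\it Claim.} For $j$ large enough, every clean interval $U\subset J_j$ carries a continuous piecewise affine function $g$, with at most $2D$ break points, such that $|\sigma-g|\le nD$ on $U\setminus\Spec$.

\smallskip
Let $\rho$ range over the finitely many ratios $\hmu(y)/\cA(y)$, $y\in\cF$, and put $I_\rho(s):=[\rho s-n,\rho s+n]$. For $j$ large, the sets $\bigcup_{s\in U}I_\rho(s)$ for distinct values of $\rho$ are disjoint. Let $d_1(t)\le\dots\le d_D(t)$ be the degrees of a homogeneous basis of $h^*(t)$.

By Proposition~\ref{prop:jump}, at $s\in U\cap\Spec$ the polynomial $P_t$ changes by a sum of polynomials, each of which vanishes at $z=1$ and has its exponents in one of the $I_\rho(s)$. So the number of degrees in each $I_\rho(s)$ is unchanged, and so are the degrees outside these intervals. It follows that, if $d_i$ jumps at $s$, then $d_i(s-)$ and $d_i(s+)$ lie in the same $I_\rho(s)$.

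If $s<s'$ are consecutive jumps of $d_i$ in $U$, its value between them lies in $I_\rho(s)\cap I_{\rho'}(s')$. This forces $\rho=\rho'$, and gives $|d_i(t)-\rho t|\le n$ for $s<t<s'$. Denoting by $s_0$ and $s_1$ the first and last jumps of $d_i$ in $U$, we obtain
$$
\big|d_i(t)-\rho\min(\max(t,s_0),s_1)\big|\le n,\qquad t\in U\setminus\Spec.
$$
If $d_i$ does not jump, it is constant. Summing over $i$ proves the Claim.

\smallskip
If $[t,t+Mw]\subset U$ contains no break point of $g$, the Claim gives
$$
\Big|\sigma(t+w)-\sigma(t)-\frac{\sigma(t+Mw)-\sigma(t)}{M}\Big|\le2nD\Big(1+\frac1M\Big)
$$
whenever the left hand side is defined. This excludes a proportion of $U$ of at most $(2D+1)Mw/\ell$. We let $j\to\infty$ using \eqref{eq:law}, then let $\cF$ exhaust the visible roots, and finally let $\ell\to\infty$. We find that
$$
|F_w-F_{Mw}/M|\le2nD(1+1/M)\qquad\mbox{almost everywhere.}
$$
As $M\to\infty$, each $F^y_{Mw}/M$ converges uniformly to its mean, and its $L^1$-norm stays below $2nDw/\cA(y)$. Hence $F_{Mw}/M\to aw$ in $L^1(\Omega)$, and the lemma follows.
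\end{proof}

\subsection{The variance estimate}\label{sec:variance}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Since $\R$ is dense in $\Omega$, a character of $\Omega$ is determined by its restriction $t\mapsto e^{2\pi i\lambda t}$. The frequencies $\lambda$ which occur in $F^y_w$ are rational multiples of $1/\cA(y)$. The Fourier transforms of the functions $F^\kappa_w-a_\kappa w$ thus have pairwise disjoint supports.

By Lemma~\ref{lem:bounded}, $F_w$ lies in $L^2(\Omega)$. Each $F^\kappa_w$ therefore has square summable Fourier coefficients, and Parseval's identity gives
$$
\sum_\kappa\Var(F^\kappa_w)=\Var(F_w)\le4n^2D^2.
$$
An integer-valued random variable with mean $b$ has variance at least $\{b\}(1-\{b\})$, where $\{b\}$ is the fractional part. If $\kappa_1,\dots,\kappa_l$ are distinct classes which contain actions of visible orbits, we infer that
$$
\sum_{i=1}^l\{a_{\kappa_i}w\}\big(1-\{a_{\kappa_i}w\}\big)\le4n^2D^2\qquad\mbox{for all }w>0.
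$$
By Lemma~\ref{lem:density}, each $a_{\kappa_i}$ is nonzero. The average of each term over $w\in[0,T]$ thus tends to $1/6$ as $T\to\infty$, and $l\le24n^2D^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
This is Proposition~\ref{prop:main} under its first assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $p=2$. By Lemma~\ref{lem:positive} all drifts are nonnegative, so Proposition~\ref{prop:main} applies. The actions of the essential simple closed characteristics therefore lie in at most $24n^2D^2$ commensurability classes. All these orbits are dyadic, and by Lemma~\ref{lem:simult} each class contains at most $D$ of them.
\end{proof}

\end{document}
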